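# Almost Reducibility and the Sodin–Yuditskii Class for Schrödinger Operators with Several Frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every subcritical analytic $SL(2,\mathbb R)$ cocycle over a Diophantine rotation of a torus of any dimension is almost reducible. This is the almost reducibility conjecture for several Diophantine frequencies. Consequently, near each subcritical energy, an analytic quasi-periodic Schrödinger operator has homogeneous spectrum, which is purely absolutely continuous for every phase. The potential is not assumed to be small.

Conversely, if such an operator is reflectionless on a Parreau–Widom spectrum, in particular if it lies in the Sodin–Yuditskii class, then almost every energy in its spectrum is subcritical and analytically reducible.

## 1. Introduction

This paper asks which quasi-periodic Schrödinger operators are reflectionless and have homogeneous spectrum. For analytic potentials with any number of Diophantine frequencies, we show that subcriticality, a condition on Lyapunov exponents alone, is sufficient. We also show that it is necessary outside a closed null set of energies.

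We begin with the terminology. A compact set $\mathcal E\subset\mathbb R$ is *homogeneous* (Carleson [12]) if, for some $c>0$,
$$|\mathcal E\cap(E-\delta,E+\delta)|\ge c\delta,\qquad E\in\mathcal E,\ 0<\delta\le1. \tag{1.1}$$
An operator is *reflectionless* on a set if the boundary values of its two Weyl functions are complex conjugate almost everywhere on that set. The operators that are reflectionless on a homogeneous spectrum form the *Sodin–Yuditskii class*. They are almost periodic [27], [28], and Gesztesy and Yuditskii [19] proved that their spectra are purely absolutely continuous. A local and more general form of the latter result is due to Poltoratski and Remling [25].

These theorems start from the spectrum. When an operator is given by its potential, the difficulty lies in verifying their hypotheses. We study this problem for
$$(H_xu)_n=u_{n+1}+u_{n-1}+v(x+n\omega)u_n,\qquad x\in\mathbb T^d=\mathbb R^d/\mathbb Z^d, \tag{1.2}$$
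where $v$ is real analytic and $d\ge1$. The frequency vector is always *Diophantine*: for some $\gamma>0$ and $\tau>d$,
$$\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge\gamma|k|^{-\tau},\qquad k\in\mathbb Z^d\setminus\{0\}. \tag{1.3}$$
The spectrum $\mathcal E$ of $H_x$ does not depend on $x$. The eigenvalue equation is described by the cocycle
$$A^z(x)=\begin{pmatrix}z-v(x)&-1\\1&0\end{pmatrix}. \tag{1.4}$$
An analytic cocycle is *subcritical* if its Lyapunov exponent vanishes for all complex phases near the real torus. It is *almost reducible* if analytic conjugations bring it arbitrarily close to a constant (see Definition 2.1).

Eliasson [17] developed the theory of cocycles close to constants, for every $d$. Homogeneity of the spectrum in that regime was proved by Damanik, Goldstein, and Lukic [15] and by Leguil, You, Zhao, and Zhou [23].

The almost reducibility conjecture, formulated in [5] and central to Avila's global theory [2], asserts that subcriticality can replace closeness to a constant. For $d=1$ it was proved by Avila [1], [3], and Ge [18] gave another proof for Schrödinger cocycles with Diophantine frequency. Homogeneity of the subcritical spectrum for one frequency, under a Diophantine condition, was deduced in [23]. In the opposite direction, again for $d=1$, Avila and Krikorian [6] and Avila, Fayad, and Krikorian [4] obtained analytic conjugacies to rotations at almost every energy with zero exponent.

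These global results rest on tools specific to one frequency, such as renormalization and quantization of the acceleration. For $d\ge2$, even the small-coupling theory fails to be uniform in the frequency (Bourgain [8]). We know of no earlier proof of the conjecture for $d\ge2$.

In Section 2 we show that subcriticality improves itself. The transfer matrices $A_n$, which a priori grow subexponentially in a complex strip, in fact satisfy
$$\log\|A_n\|\le\exp\big(C(\log\log n)^2\big) \tag{1.5}$$
in a smaller strip. The proof plays the concentration of plurisubharmonic functions against the negative curvature of $SL(2,\mathbb C)/SU(2)$.

In Section 3 we deduce our principal result, Theorem 3.2:
$$\text{subcritical}\ \Longrightarrow\ \text{almost reducible},\qquad\text{for every }d\ge1. \tag{1.6}$$

Section 4 contains the spectral consequences, which are local in the energy (Theorem 4.1). In particular, if all energies in $\mathcal E$ are subcritical, then every $H_x$ belongs to the Sodin–Yuditskii class and
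$$\sigma_{\rm ac}(H_x)=\mathcal E,\qquad\sigma_{\rm sc}(H_x)=\sigma_{\rm pp}(H_x)=\emptyset,\qquad x\in\mathbb T^d. \tag{1.7}$$

Section 5 gives the converse, Theorem 5.1. If $H_x$ is reflectionless on $\mathcal E$ and $\mathcal E$ is a Parreau–Widom set, then the subcritical energies form a relatively open subset of $\mathcal E$ of full measure. We do not decide whether the remaining null set is empty when $\mathcal E$ is homogeneous, and we make no claim about Liouville frequencies.

The known results that we use are stated in Appendices A and B. The spectral theorems are written for the lattice operators (1.2). Theorem 3.2 concerns general cocycles, so it also applies to the first return cocycle of $-d^2/dt^2+V$, for analytic quasi-periodic $V$ with Diophantine frequencies.

## 2. Growth of Subcritical Cocycles

The aim of this section is the bound (1.5).

Let $|\cdot|$ be the maximum norm on $\mathbb R^d$, and put $\mathbb T^d_r=\{x+iy: x\in\mathbb T^d,\ |y|<r\}$. *Analytic on $\mathbb T^d_r$* means bounded and holomorphic there, and *real* means real on $\mathbb T^d$. We write $\|F\|_r$ and $\|F\|_0$ for the supremum norms on $\mathbb T^d_r$ and $\mathbb T^d$. Gradients are measured in the $\ell^1$ norm. We set
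$$S_n\phi=\sum_{t=0}^{n-1}\phi(\cdot+t\omega),\qquad B*A=B(\cdot+\omega)AB^{-1},$$
and $R_\theta$ denotes the rotation by $2\pi\theta$. Constants $C,c>0$ may change from line to line.

**Definition 2.1.** Let $A:\mathbb T^d\to SL(2,\mathbb R)$ be analytic. For $n\ge0$ put $A_n(x)=A(x+(n-1)\omega)\cdots A(x)$ and $A_{-n}(x)=A_n(x-n\omega)^{-1}$, and define
$$L(A,y)=\lim_{n\to\infty}\frac1n\int_{\mathbb T^d}\log\|A_n(x+iy)\|\,dx .$$

(i) $A$ is *subcritical* if $L(A,y)=0$ for all $y$ near $0$.

(ii) $A$ is *almost reducible* if there are $r>0$ and maps $B_j:\mathbb T^d\to PSL(2,\mathbb R)$, analytic on $\mathbb T^d_r$, such that $B_j*A$ converges to a constant uniformly on $\mathbb T^d_r$.

The first lemma is an averaged relative of the avalanche principle of Goldstein and Schlag [20]; see also [10]. The connection of that principle with negative curvature is discussed in [24]. Our version needs neither a positive exponent nor small exceptional sets.

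**Lemma 2.2.** *Let $A:\mathbb T^d\to SL(2,\mathbb C)$ be continuous. Put $u_n=\log\|A_n\|$, $\Lambda_n=\int u_n\,dx$, $L=\lim\Lambda_n/n$, and*
$$e(n)=1+\max_{m\in\{n,2n,3n,4n\}}\|u_m-\Lambda_m\|_{L^1}.$$
*Then, with an absolute constant $c_1$,*
$$\Lambda_{2n}-\Lambda_n\le nL+c_1\sum_{j\ge0}2^{-j}e(2^jn),\qquad n\ge1. \tag{2.1}$$

*Proof.* For $g_0,\dots,g_3\in SL(2,\mathbb C)$ put $d_{ij}=\log\|g_jg_i^{-1}\|$. This is half the distance between $g_i^{-1}SU(2)$ and $g_j^{-1}SU(2)$ in hyperbolic three-space. Gromov's four-point inequality for that space gives, with an absolute constant $c_0$,
$$d_{02}+d_{13}\le\max\{d_{01}+d_{23},\ d_{03}+d_{12}\}+c_0 .$$
Apply this to $g_i=A_{t_i}(x)$, first with the times $(0,n,2n,3n)$ and then with $(0,n,2n,4n)$. Integrating over $x$ and putting $c_1=c_0+4$, we obtain
$$2\Lambda_{2n}\le\max\{2\Lambda_n,\ \Lambda_{3n}+\Lambda_n\}+c_1e(n), \tag{2.2}$$
$$\Lambda_{2n}+\Lambda_{3n}\le\max\{\Lambda_n+\Lambda_{2n},\ \Lambda_{4n}+\Lambda_n\}+c_1e(n). \tag{2.3}$$

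Let $D_n=\Lambda_{2n}-\Lambda_n$, and suppose $D_n>c_1e(n)$. Then the maximum in (2.2) is its second entry, so
$$\Lambda_{3n}-\Lambda_n\ge2D_n-c_1e(n)>c_1e(n).$$
Hence the maximum in (2.3) is also its second entry, and
$$D_{2n}\ge2\big(D_n-c_1e(n)\big). \tag{2.4}$$

Denote the last term of (2.1) by $T_n$. We may assume that $D_n>T_n$. Since $T_n=c_1e(n)+T_{2n}/2$, inequality (2.4) gives $D_{2n}-T_{2n}\ge2(D_n-T_n)$. By induction, $D_{2^jn}\ge2^j(D_n-T_n)$. Since $D_m/m\to L$, this proves (2.1). ∎

**Theorem 2.3.** *Let $A$ be analytic on $\mathbb T^d_h$, $0<h\le1$, and suppose that $L(A,y)=0$ for $|y|<h$. Then there is $C_0>0$ such that*
$$\log\|A_n\|_{h/2}\le\Gamma(t):=\exp\big(C_0(\log\log t)^2\big),\qquad |n|\le t,\ t\ge3. \tag{2.5}$$

*Proof.* A matrix in $SL(2,\mathbb C)$ has the same norm as its inverse, so it suffices to consider $n\ge1$. The functions $u_n=\log\|A_n\|$ are nonnegative, continuous and plurisubharmonic. Let $\sigma\in(0,1)$ be the exponent in Lemma A.1, and put
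$$\vartheta=1-\sigma/2,\qquad\delta_j=2^{-j-3}h,\qquad r_0=h,\qquad r_{j+1}=r_j-2\delta_j .$$
Then $r_j>h/2$. We prove by induction that
$$u_n\le K_j\,n^{\vartheta^j}\quad\text{on }\mathbb T^d_{r_j},\quad n\ge1,\qquad\text{with }1\le K_j\le e^{C(j+1)^2}. \tag{2.6}$$
For $j=0$ take $K_0=1+\log\|A\|_h$.

Assume (2.6), write $\beta=\vartheta^j$, and fix $|y|<r_j-\delta_j$. The identity
$$A_m(\zeta+t\omega)=A_t(\zeta+m\omega)A_m(\zeta)A_t(\zeta)^{-1}$$
shows that
$$|u_m(\cdot+t\omega)-u_m|\le2K_jt^\beta . \tag{2.7}$$
For $m\le4n$, average (2.7) over $0\le t<k=\lceil\sqrt n\,\rceil$ and apply Lemma A.1 with $M=4K_jn^\beta$. For the cocycle $A(\cdot+iy)$ this gives
$$e(n)\le1+2K_jn^{\beta/2}+C\delta_j^{-1}K_jn^{\beta-\sigma/2}\le C\delta_j^{-1}K_jn^{\vartheta\beta}.$$
Since $L(A,y)=0$ and $\vartheta\beta\le\vartheta<1$, Lemma 2.2 yields
$$\Lambda_{2n}-\Lambda_n\le C\delta_j^{-1}K_jn^{\vartheta\beta},$$
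with $C$ independent of $j$ and $y$.

Sum this over the powers of two, starting from $\Lambda_1\le K_j$. Then pass to general $n$ by its binary expansion and the subadditivity of $\Lambda_n$. Each of the two geometric sums costs a factor $C/\beta$. Therefore
$$\int_{\mathbb T^d}u_n(x+iy)\,dx\le C\delta_j^{-1}\beta^{-2}K_jn^{\vartheta\beta},\qquad|y|<r_j-\delta_j .$$
Because $u_n\ge0$, the submean inequality on polydiscs of radius $\delta_j$ turns this into a pointwise bound on $\mathbb T^d_{r_{j+1}}$, at the cost of a factor $C\delta_j^{-d}$. We may thus take
$$K_{j+1}=C\delta_j^{-d-1}\vartheta^{-2j}K_j .$$
This recursion has the growth stated in (2.6).

Finally, for $n\le t$ use (2.6) with the least $j$ such that $\vartheta^j\log t\le1$. Then $j+1\le C\log\log t$, and (2.5) follows. ∎

## 3. Almost Reducibility

We now convert the growth bound into a conjugacy. Let $c_*$ and $D$ be the constants in Theorem A.2. We say that $A$ is of *Eliasson type* if there are $0<r\le1$, a real $SL(2)$-valued $B$ analytic on $\mathbb T^d_r$, and $\theta\in\mathbb R$ such that
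$$\|B*A-R_\theta\|_r<c_*r^D. \tag{3.1}$$
By Theorem A.2, such a cocycle is almost reducible. Condition (3.1) persists under small analytic perturbations of $A$.

The following criterion will be used here and in Section 5.

**Lemma 3.1.** *There is $\kappa=\kappa(\omega)>0$ with the following property. Let $A$ be subcritical or homotopic to a constant. Suppose that for arbitrarily small $\eta>0$ there is a real $SL(2)$-valued $B$, analytic on $\mathbb T^d_s$ with $s=\eta^\kappa$, such that*
$$\log\|B\|_s\le1/s,\qquad\|B*A\|_0\le e^\eta. \tag{3.2}$$
*Then $A$ is of Eliasson type.*

*Proof.* Let $\nu$ be as in (A.4), and define $\kappa$ by $\kappa(5+2\nu)D=1/2$. In the unitary basis that diagonalizes the rotations,
$$B*A=\begin{pmatrix}p&q\\q^*&p^*\end{pmatrix},\qquad pp^*-qq^*=1,$$
where $p^*(\zeta)=\overline{p(\bar\zeta)}$. On $\mathbb T^d$ this matrix has norm $|p|+|q|$, and $|p|\ge1$. Hence $\|p\|_0\le2$ and $\|q\|_0\le2\eta$. On $\mathbb T^d_s$ all entries are bounded by $e^{3/s}$ when $\eta$ is small. By (A.2),
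$$\|p\|_{s^2}\le C,\qquad\|q\|_{s^2}\le C\eta .$$

On $\mathbb T^d_{s^2}$ we therefore have $pp^*=1+O(\eta^2)$ and $c\le|p|\le C$. Write
$$p/\sqrt{pp^*}=e^{2\pi i(m\cdot\zeta+\phi(\zeta))},$$
with $m\in\mathbb Z^d$ and $\phi$ real and periodic. Then $B*A=R_{m\cdot\zeta+\phi}+O(\eta)$. Cauchy's estimate bounds the gradient of $m\cdot\zeta+\phi$ by $Cs^{-2}$ on $\mathbb T^d_{s^2/2}$. With $\theta=\int\phi\,dx$, it follows that
$$|m|+\|\phi-\theta\|_{s^2/2}\le Cs^{-2}.$$

By (A.4), $\phi-\theta=\psi(\cdot+\omega)-\psi$, where $\psi$ is real and $\|\psi\|_{s^2/4}\le Cs^{-2-2\nu}$. Put $r=s^{5+2\nu}$, so that $r^D=\sqrt\eta$. By Cauchy's estimate, $|\operatorname{Im}\psi|\le1$ on $\mathbb T^d_r$. Consequently
$$\|(R_{-\psi}B)*A-R_{m\cdot\zeta+\theta}\|_r\le C\eta. \tag{3.3}$$
If $m=0$, this gives (3.1) for small $\eta$. That is the case when $A$ is homotopic to a constant.

If $m\ne0$, choose $|y|=r/2$ with $m\cdot y\ge r/2$. On $\mathbb T^d+iy$, the cocycle in (3.3) is then within $O(\eta)$ of a diagonal cocycle with entries of moduli $e^{\pm2\pi m\cdot y}$. Since $\eta=o(r)$, the cone in which the expanding coordinate dominates is invariant and uniformly expanded. Thus $L(A,y)>0$. For subcritical $A$ this is impossible once $\eta$ is small. ∎

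We can now prove the main theorem.

**Theorem 3.2.** *Let $d\ge1$ and let $\omega$ satisfy (1.3). Every subcritical analytic cocycle $A:\mathbb T^d\to SL(2,\mathbb R)$ is of Eliasson type. In particular, it is almost reducible.*

*Proof.* We use a Lyapunov metric, the standard device for conjugating a cocycle with zero exponent close to isometries (cf. [7]). Theorem 2.3 will show that this metric is analytic on a sufficiently wide strip.

Let $h$ and $\Gamma$ be as in Theorem 2.3. For small $\eta>0$ put
$$Q=\sum_{n\in\mathbb Z}e^{-\eta|n|}A_n^{T}A_n,\qquad K=\Gamma(\eta^{-2})=\eta^{-o(1)}.$$
On $\mathbb T^d_{h/2}$, the terms with $|n|\le\eta^{-2}$ have norm at most $e^{2K}$. The other terms have norm at most $e^{-\eta|n|/2}$, since for them $2\Gamma(|n|)\le\frac12|n|^{1/2}\le\frac12\eta|n|$. As $K\gg\log(1/\eta)$, we get $\|Q\|_{h/2}\le e^{4K}$. For real $x$ we have $Q(x)\ge I$ and
$$e^{-\eta}Q(x)\le A(x)^TQ(x+\omega)A(x)\le e^\eta Q(x). \tag{3.4}$$

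Let $F$ be either $\operatorname{tr}Q$ or $\det Q$. Then $F\ge1$ on $\mathbb T^d$ and $\|F\|_{h/2}\le e^{9K}$. By (A.3),
$$\|\nabla F\|_{c/K}\le CK\|F\|_0. \tag{3.5}$$
Hence $F\ge\frac12\|F\|_0$ on some real ball of radius $c/K$. Every orbit of the rotation enters this ball within $n_0=CK^\nu$ steps. By (3.4), for real $x$ and $0\le n\le n_0$,
$$F(x+n\omega)\le\Theta F(x),\qquad\Theta=\exp\big(2\eta n_0+2\Gamma(n_0)\big).$$

Here the strength of (2.5) is needed. Since $\log\log n_0=O(\log\log\log(1/\eta))$, we have $\Gamma(n_0)=o(\log(1/\eta))$, and so $\Theta=\eta^{-o(1)}$.

We have shown that $F\ge\|F\|_0/(2\Theta)$ on all of $\mathbb T^d$. By (3.5), $\operatorname{Re}F\ge1/2$ on $\mathbb T^d_\rho$, where $\rho=c/(K\Theta)=\eta^{o(1)}$. Taking principal roots, define
$$B=\frac{Q+(\det Q)^{1/2}I}{(\det Q)^{1/4}\big(\operatorname{tr}Q+2(\det Q)^{1/2}\big)^{1/2}} .$$
This map is analytic on $\mathbb T^d_\rho$, and $\log\|B\|_\rho\le CK$. On $\mathbb T^d$ it is the positive square root of $Q/\sqrt{\det Q}$, so it is real and has determinant one.

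By (3.4), $\det Q(x)\le e^{2\eta}\det Q(x+\omega)$, and hence $(B*A)^T(B*A)\le e^{2\eta}I$ on $\mathbb T^d$. Since $\rho\ge\eta^\kappa$ and $CK\le\eta^{-\kappa}$ for small $\eta$, condition (3.2) holds. Lemma 3.1 completes the proof. ∎

## 4. Homogeneity of the Spectrum and Its Spectral Type

We return to the operators (1.2). An energy $E$ is called subcritical if $A^E$ is subcritical. We write $L(z)=L(A^z,0)$, and $N$ denotes the integrated density of states. The passage from small gaps and Hölder continuity to homogeneity follows the pattern of [15] and [23].

**Theorem 4.1.** *Let $E_0\in\mathcal E$ be subcritical. Then there is an open interval $I\ni E_0$ with the following properties.*

*(i) Every $E\in\mathcal E\cap I$ is subcritical.*

*(ii) There is $C>0$ such that, whenever $E\in\mathcal E$ and $(E-\delta,E+\delta)\subset I$,*
$$|\mathcal E\cap(E-\delta,E+\delta)|\ge\delta-C\delta^2. \tag{4.1}$$

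*(iii) For every $x\in\mathbb T^d$, $H_x$ is reflectionless on $\mathcal E\cap I$ and has purely absolutely continuous spectrum in $I$.*

*If all energies in $\mathcal E$ are subcritical, then every $H_x$ belongs to the Sodin–Yuditskii class and (1.7) holds.*

*Proof.* By Theorem 3.2, $A^{E_0}$ is of Eliasson type. This is the only property of $E_0$ that we use. Choose an open interval $I\ni E_0$, of length less than $1/2$, on which (3.1) holds for $A^E$ with the same $B$, $r$ and $\theta$.

For $E\in I$ and small $\varepsilon$, Theorem A.2 gives a conjugacy $B_{E,\varepsilon}$ taking $A^E$ to within $\varepsilon$ of a constant on $\mathbb T^d_{r/2}$, with
$$\|B_{E,\varepsilon}\|_0\le C\varepsilon^{-D},\qquad|\deg B_{E,\varepsilon}|\le C|\log\varepsilon|^D. \tag{4.2}$$
These bounds are uniform in $E$. Let $e^{t}$ be the spectral radius of the constant.

(i) If $E\in\mathcal E$, then $A^E$ is not uniformly hyperbolic. Lemma A.3 gives $t\le C\sqrt\varepsilon$, and then $L(A^E,y)\le C\sqrt\varepsilon$ for $|y|<r/2$. Let $\varepsilon\to0$.

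(ii) For $E\in\mathcal E\cap I$, apply $B_{E,\varepsilon}$ to $A^{E+i\eta}$, with $\varepsilon=\eta^{1/(2D+1)}$. By (4.2), the result is within $C\varepsilon$ of the same constant on $\mathbb T^d$. Hence $L(E+i\eta)\le C\eta^a$, where $a=1/(4D+2)$. The Thouless formula (B.1) gives
$$N(E+\eta)-N(E-\eta)\le\frac2{\log2}\big(L(E+i\eta)-L(E)\big)\le C\eta^a. \tag{4.3}$$

Next let $J$ be a component of $I\setminus\mathcal E$ of length at least $\ell$, with $\ell$ small. On $J$ we have $L\ge0$, and $L''\le-c$ by (B.1). Therefore $L(E)\ge c\ell^2$ at the midpoint $E$ of $J$.

Take $\varepsilon=\ell^5$. By Lemma A.3, $t\ge c\ell^2-C\ell^{5/2}\gg\sqrt\varepsilon$, so the conjugated cocycle has rotation number in $\frac12\mathbb Z$. By (4.2) and the transformation rule for rotation numbers, the value of $N$ on $J$ satisfies
$$N|_J\in k\cdot\omega+\mathbb Z\quad\text{for some }|k|\le C|\log\ell|^D .$$

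On distinct components, $N$ takes distinct values. If both components have length at least $\ell$, these values differ by at least $c|\log\ell|^{-D\tau}$, by (1.3). By (4.3), the components are then at distance at least $c|\log\ell|^{-D\tau/a}$. In particular, after adjusting $c$,
$$\operatorname{dist}(J,J')\ge c\min\{|J|,|J'|\}^{1/2},\qquad J\ne J'. \tag{4.4}$$

Now let $E$ and $\delta$ be as in (ii). List the components meeting $(E-\delta,E+\delta)$ as $J_1,J_2,\dots$, in order of decreasing length. For $j\ge2$, two of the first $j$ components are within distance $2\delta/(j-1)$ of each other. By (4.4), $|J_j|\le C\delta^2/(j-1)^2$. The component $J_1$ lies on one side of $E$, so it removes length at most $\delta$ from the interval. Summing gives (4.1).

(iii) By (i), $L=0$ on $\mathcal E\cap I$. By Theorem B.1, every $H_x$ is reflectionless there. By (4.1), no point of $\mathcal E\cap I$ is a point of density zero for this set. Theorem B.2 therefore excludes singular spectrum in $I$.

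The last assertion follows from (ii), (iii) and the compactness of $\mathcal E$. ∎

## 5. Reflectionless Operators with Parreau–Widom Spectrum

This last section reverses the direction of Theorem 4.1. For finite-gap spectra, the Weyl functions continue analytically across the bands (cf. De Concini and Johnson [16]). A Cantor set permits no such continuation. We use instead the fact that, near a typical point, the spectrum looks like a band at all small scales, and that this controls the Weyl functions uniformly in the phase.

**Theorem 5.1.** *Suppose that $\mathcal E$ is a Parreau–Widom set and that some $H_x$ is reflectionless on $\mathcal E$. Then the subcritical energies form a relatively open subset of $\mathcal E$ of full Lebesgue measure. For almost every $E\in\mathcal E$, the cocycle $A^E$ is analytically conjugate to a constant rotation.*

By Theorem B.1, all $H_x$ are then reflectionless on $\mathcal E$. For $z\in\mathbb C_+$, let $m_\pm(z,x)$ be the Weyl functions (B.2). Using principal branches, put
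$$f=m_--m_+,\qquad U=f^{-1/2}\begin{pmatrix}m_-&m_+\\1&1\end{pmatrix},\qquad\lambda=\log m_-+\tfrac12\log f(\cdot+\omega)-\tfrac12\log f .$$
Then $\det U=1$. From (B.3) one finds $e^{2\lambda}=m_-/m_+$ and, for any $z'\in\mathbb C$,
$$U(x+\omega)^{-1}A^{z'}(x)U(x)=\left[I+\frac{z'-z}{f(x+\omega)}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\right]\begin{pmatrix}e^{\lambda(x)}&0\\0&e^{-\lambda(x)}\end{pmatrix}. \tag{5.1}$$
Here and below, an omitted energy argument is $z$. Finally, put $w(z)=\int\lambda(z,x)\,dx$ and $\mu=\lambda-w$. Then $\operatorname{Re}w=L$.

We first collect the estimates for real phases.

**Lemma 5.2.** *For almost every $E\in\mathcal E$ the following holds. Fix $K>1$, and put $z=E+i\eta$ and $z'=E+i\eta/K$. As $\eta\downarrow0$, one has $L(z)\to0$ and, uniformly in $x\in\mathbb T^d$ and $n\ge0$,*
$$f=(2i+o(1))\operatorname{Im}m_-,\qquad m_\pm(z')-m_\pm(z)=o(|f|), \tag{5.2}$$
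$$\operatorname{Re}S_n\mu=o(1),\qquad S_n\big(\mu(z')-\mu(z)\big)=o(1), \tag{5.3}$$
$$\eta\sum_{t=1}^n|f(x+t\omega)|^{-1}\le2nL(z)+o(1). \tag{5.4}$$

*Proof.* We use twice the following consequence of the gradient estimate for harmonic functions. Suppose that the real or imaginary part of a holomorphic function is within $o(1)$ of a constant on the discs with centres $E+it$ and radii $t/2$, for $\eta/K\le t\le\eta$. Then the values of the function at $z$ and $z'$ differ by $o(1)$.

*Proof of (5.2).* Let $E$ be a density point of $\mathcal E$. For each $T\in PSL(2,\mathbb R)$, the function $f_T=Tm_--Tm_+$ is Herglotz and has argument $\pi/2$ almost everywhere on $\mathcal E$. By the Poisson formula, $\arg f_T\to\pi/2$ nontangentially at $E$, uniformly in $T$ and $x$. Hence
$$f_T(z')/f_T(z)=1+o(1). \tag{5.5}$$

Choose $T$ so that $Tm_-(z)=e^{i\alpha}$ and $T\overline{m_+(z)}=e^{i(\pi-\alpha)}$ for some $\alpha\in(0,\pi)$. Then $f_T(z)=2e^{i\alpha}$, so $\alpha\to\pi/2$. Thus the hyperbolic distance between $m_-$ and $\overline{m_+}$ is $o(1)$ at $z$, and likewise at $z'$.

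It follows that $f_T=(2i+o(1))\operatorname{Im}Tm_-$ at both points, for all $T$. Now choose $T$ sending $m_-(z)$ and $m_-(z')$ to the imaginary axis. Then (5.5) shows that their hyperbolic distance is $o(1)$. These facts give (5.2).

*Proof of (5.3).* Let $G$ be the Green function of $\overline{\mathbb C}\setminus\mathcal E$, and let $J_j$ be the bounded gaps. Put
$$W(z)=\sum_j\sup_{t\in J_j}G(z,t).$$
In terms of the Weyl solutions,
$$e^{2S_n\lambda}=\prod_{t=0}^{n-1}\frac{m_-}{m_+}(x+t\omega)=\frac{u^-_{n-1}u^+_{-1}}{u^-_{-1}u^+_{n-1}} .$$
This function of $z$ has modulus one almost everywhere on $\mathcal E$ and a pole of order $2n$ at infinity. Its other zeros and poles are zeros of the diagonal Green's functions $g_{-1}$ and $g_{n-1}$. There are at most two of them, counted with multiplicity, in each $J_j$. Applying Theorem B.3 to the factors gives
$$|\operatorname{Re}S_n\lambda(z,x)-nG(z,\infty)|\le W(z). \tag{5.6}$$

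We claim that $W\to0$ nontangentially at almost every $E\in\mathcal E$. Let $\xi_j$ be the midpoint of $J_j$, and put $W_0=\sum_jG(\cdot,\xi_j)$. This sum is finite on $\mathbb C_+$ by the Parreau–Widom condition and Harnack's inequality. Each term is the Poisson integral of nonnegative boundary values that vanish on $\mathcal E$. By monotone convergence, the same is true of $W_0$. Hence $W_0\to0$ nontangentially almost everywhere on $\mathcal E$.

To compare $W$ with $W_0$, use a Möbius map taking $z$ to infinity and $\mathbb R$ to the unit circle. Then $G(z,\cdot)$ becomes a constant plus $\int\log|\cdot-\zeta|\,dm(\zeta)$, for a positive measure $m$ on the image of $\mathcal E$. Since $\log|\sin t|$ is concave between its singularities, $G(z,\cdot)$ is concave in the angle on each gap.

If $E$ is a density point, then $\operatorname{dist}(E,J_j)\ge c|J_j|$ for all $j$. For $z$ in a fixed cone at $E$, the two halves of each $J_j$ therefore subtend comparable angles. Concavity and nonnegativity give $W(z)\le CW_0(z)$, which proves the claim.

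Dividing (5.6) by $n$ and averaging over $x$ shows that $L=G(\cdot,\infty)$ in that cone. Thus $L(z)\to0$, and (5.6) gives the first part of (5.3). The second part follows from the observation at the start of the proof.

*Proof of (5.4).* By (B.3), $\operatorname{Im}m_-(x+\omega)=\eta+\operatorname{Im}m_-(x)/|m_-(x)|^2$. Using $s\le-\log(1-s)$, we get
$$\frac{\eta}{|f(x+\omega)|}\le\frac{\eta}{\operatorname{Im}m_-(x+\omega)}\le\log\frac{|m_-(x)|^2\operatorname{Im}m_-(x+\omega)}{\operatorname{Im}m_-(x)} .$$
By (5.2), the sum of the right-hand side over $n$ steps is $2\operatorname{Re}S_n\lambda+o(1)$. Now use (5.3). ∎

Fix $E$ as in Lemma 5.2, fix $0<\varepsilon<1/10$, and put $K=2^{1/\varepsilon}$. Call a pair $(\eta,\rho)$ *admissible* if $v$, $m_\pm$, $\log f$ and $\mu$, taken at $z=E+i\eta$, are analytic on $\mathbb T^d_\rho$ and satisfy there
$$|\nabla\log f|\le1/\rho,\qquad|\operatorname{Re}S_n\mu|\le(1+nL(z))^\varepsilon,\quad n\ge0. \tag{5.7}$$
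The next lemma approaches the spectrum by the factor $2^{-1/\varepsilon}$, while shrinking the strip only by the factor $\varepsilon/2$.

**Lemma 5.3.** *There is $\eta_0>0$ such that, if $\eta\le\eta_0$ and $(\eta,\rho)$ is admissible, then $(\eta/K,\varepsilon\rho/2)$ is admissible. Moreover,*
$$|m_\pm(z')-m_\pm(z)|\le|f(z)|/4\quad\text{on }\mathbb T^d_{\rho/2}. \tag{5.8}$$

*Proof.* All $o(1)$ terms refer to $\eta\to0$ and are independent of $\rho$. Put $\ell=L(z)$ and $\ell'=L(z')$. Harnack's inequality gives $\ell\le K\ell'$. Choose an integer $n_1$ with $10\le n_1\ell'\le11$. For $0\le n\le n_1$, (5.7) gives
$$|\operatorname{Re}S_n\mu|\le(12K)^\varepsilon\le3,\qquad|\operatorname{Re}S_n\lambda|\le11K+3\quad\text{on }\mathbb T^d_\rho. \tag{5.9}$$

*Step 1: the new cocycle is almost diagonal.* Let $M_n=U(\cdot+n\omega)^{-1}A_n^{z'}U$. By (5.1), $M_n$ is a product of factors $(I+X_t)\Delta_t$ with $\Delta_t$ diagonal. Put $\Pi_t=\Delta_t\cdots\Delta_1$. Then
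$$M_n=\Pi_n(I+\Pi_n^{-1}X_n\Pi_n)\cdots(I+\Pi_1^{-1}X_1\Pi_1).$$
The matrices $\Pi_t$ are bounded by (5.9). By (5.7), $|f(x+iy)|\ge|f(x)|/e$, so (5.4) gives $\sum_{t\le n_1}\|X_t\|\le CK$ at each point of $\mathbb T^d_\rho$. Therefore $\|M_n\|_\rho\le C_K$ for $n\le n_1$.

Put $P=U(z)^{-1}U(z')$ and $a_n=S_n\mu+nw(z')$. On $\mathbb T^d$ we have $P=I+o(1)$ by (5.2), and
$$P(\cdot+n\omega)^{-1}M_nP=\operatorname{diag}\big(e^{S_n\lambda(z')},e^{-S_n\lambda(z')}\big). \tag{5.10}$$
By (5.3), it follows that
$$M_n=\operatorname{diag}(e^{a_n},e^{-a_n})+o(1),\qquad0\le n\le n_1, \tag{5.11}$$
on $\mathbb T^d$. Since $|\operatorname{Re}a_n|\le14$, both matrices are uniformly bounded on $\mathbb T^d_\rho$. Hence (A.2) extends (5.11) to $\mathbb T^d_{\rho/2}$.

*Step 2: continuation of the Weyl functions.* We have $\operatorname{Re}a_{n_1}\ge7$. By (5.11), $M_{n_1}$ contracts the disc of slopes $\{(1,\xi):|\xi|\le1\}$ by a factor at most $1/2$, and it moves the centre by $o(1)$.

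The graph transform on bounded holomorphic functions on $\mathbb T^d_{\rho/2}$ therefore has a fixed point. This is an invariant expanding line field $(1,a)^T$ with $a=o(1)$. The inverse cocycle gives an invariant contracting line field $(b,1)^T$ with $b=o(1)$.

For real $x$ these are the Weyl lines at $z'$, written in the frame $U$. Hence the formulas
$$m_-(z')=\frac{m_-+am_+}{1+a},\qquad m_+(z')=\frac{bm_-+m_+}{1+b}$$
continue the Weyl functions to $\mathbb T^d_{\rho/2}$. On this strip they give
$$m_\pm(z')-m_\pm(z)=o(|f|),\qquad\log f(z')-\log f(z)=o(1),\qquad P=I+o(1).$$
This proves (5.8). With Cauchy's estimate, it also proves the first condition in (5.7) for the new pair.

*Step 3: the Birkhoff sums.* Put $\phi=\mu(z')-\mu(z)$. For $n\le n_1$, the upper left entry on the left of (5.10) equals $e^{a_n}(1+o(1))$ on $\mathbb T^d_{\rho/2}$. By (5.3), the principal logarithm of the factor $1+o(1)$ agrees with $S_n\phi$ on $\mathbb T^d$.

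Thus $\phi$ continues to $\mathbb T^d_{\rho/2}$, and $\|S_n\phi\|_{\rho/2}=o(1)$ for $n\le n_1$. Splitting longer sums into blocks gives
$$\|S_n\phi\|_{\rho/2}\le o(1)(1+n\ell'),\qquad n\ge0 .$$
But $\|S_n\phi\|_0=o(1)$ for *all* $n$, by (5.3). Hence (A.2) yields
$$\|S_n\phi\|_{\varepsilon\rho/2}\le o(1)(1+n\ell')^\varepsilon .$$

Finally, apply (A.1) to $|\operatorname{Re}S_n\mu|$, using (5.3), (5.7) and $K^\varepsilon=2$. On $\mathbb T^d_{\varepsilon\rho/2}$ we obtain
$$|\operatorname{Re}S_n\mu|\le o(1)+\tfrac\varepsilon2(1+n\ell)^\varepsilon\le o(1)+\varepsilon(1+n\ell')^\varepsilon .$$
Adding the last two estimates proves the second condition in (5.7) for $\mu(z')$. ∎

*Proof of Theorem 5.1.* Fix $E$ as in Lemma 5.2. With $\kappa$ from Lemma 3.1, choose $\varepsilon$ so small that $K=2^{1/\varepsilon}$ satisfies
$$(2/K)^\kappa<\varepsilon/8. \tag{5.12}$$
Choose $\eta_0$ as in Lemma 5.3, and so small that $|\operatorname{Re}S_n\mu|\le1/2$ on $\mathbb T^d$ at $z=E+i\eta_0$.

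At this fixed energy, the Weyl functions are analytic in the phase on some strip. By (A.4), the sums $S_n\mu$ are bounded on a smaller strip, uniformly in $n$. By (A.1), the pair $(\eta_0,\rho_0)$ is then admissible for small $\rho_0$.

Lemma 5.3 shows that all the pairs
$$\eta_j=\eta_0K^{-j},\qquad\rho_j=\rho_0(\varepsilon/2)^j$$
are admissible. Let $m_j=m_-(E+i\eta_j,\cdot)$. By (5.8) and (5.2),
$$\|m_j\|_{\rho_j}\le C2^j,\qquad\operatorname{Im}m_j\ge c2^{-j}\ \text{ on }\mathbb T^d .$$

Define on $\mathbb T^d$
$$B_j=(\operatorname{Im}m_j)^{-1/2}\begin{pmatrix}1&-\operatorname{Re}m_j\\0&\operatorname{Im}m_j\end{pmatrix},$$
which sends $m_j$ to $i$. The functions $\operatorname{Re}m_j$ and $\operatorname{Im}m_j$ continue analytically as $(m_j+m_j^*)/2$ and $(m_j-m_j^*)/(2i)$. By Cauchy's estimate, $B_j$ is therefore analytic on the strip of width $c4^{-j}\rho_j=c'(\varepsilon/8)^j$. On that strip, $\log\|B_j\|\le C(j+1)$.

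By (B.3), $A^E(x)$ sends $m_j(x)$ to $m_j(x+\omega)-i\eta_j$. Hence $B_j*A^E$ moves $i$ by a hyperbolic distance at most $C2^j\eta_j$, and
$$\|B_j*A^E\|_0\le\exp\big(C(2/K)^j\big).$$
By (5.12), condition (3.2) holds with $\eta=C(2/K)^j$ for all large $j$. Since $A^E$ is homotopic to a constant, Lemma 3.1 shows that it is of Eliasson type. The proof of Theorem 4.1(i) now shows that $E$ is subcritical, and that theorem gives relative openness.

For $dN$-almost every $E$, the number $N(E)$ is Diophantine with respect to $\omega$ in the sense of Theorem A.2. By Theorem B.1, this also holds for Lebesgue almost every $E\in\mathcal E$. The last part of Theorem A.2 gives the conjugacy to a constant rotation. ∎

## Appendix A. Analytic Functions and Cocycles over Diophantine Rotations

We collect here the standard analytic tools used above.

Let $u$ be plurisubharmonic and bounded above on $\mathbb T^d_r$, and let $0<\theta<1$. The three lines theorem, applied to $\zeta\mapsto u(x+\zeta y)$, gives
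$$\sup_{\mathbb T^d_{\theta r}}u\le(1-\theta)\sup_{\mathbb T^d}u+\theta\sup_{\mathbb T^d_r}u. \tag{A.1}$$
In particular, for analytic $F$,
$$\|F\|_{\theta r}\le\|F\|_0^{1-\theta}\|F\|_r^\theta. \tag{A.2}$$
Combined with Cauchy's estimate, this shows that for $K\ge1$,
$$\|F\|_r\le e^K\|F\|_0\quad\Longrightarrow\quad\|\nabla F\|_{r/(2K)}\le CKr^{-1}\|F\|_0. \tag{A.3}$$

Fourier expansion and (1.3) give an exponent $\nu=\nu(d,\tau)$ with the following property. If $\phi$ is analytic on $\mathbb T^d_r$, $r\le1$, and has mean zero, then
$$\phi=\psi(\cdot+\omega)-\psi,\qquad\|\psi\|_{r/2}\le Cr^{-\nu}\|\phi\|_r, \tag{A.4}$$
where $\psi$ is real if $\phi$ is. The same computation for a smooth bump function shows, after increasing $\nu$, that every orbit segment of length $Cs^{-\nu}$ is $s$-dense in $\mathbb T^d$.

The next estimate is well known (see [9], [20]). We include the proof because the dependence on $\delta$ matters.

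**Lemma A.1.** *Let $0<\delta<r\le1$, and let $u$ be continuous and plurisubharmonic on $\mathbb T^d_r$, with $0\le u\le M$. For $|y|<r-\delta$ put $u_y=u(\cdot+iy)$. Then, with $\sigma=1/(2\tau+1)$,*
$$\Big\|\frac1kS_ku_y-\int u_y\,dx\Big\|_{L^2}\le C\delta^{-1}Mk^{-\sigma},\qquad k\ge1.$$

*Proof.* Freezing all variables but one gives a subharmonic function $g(s+it)$ on $|t|\le\delta$, periodic in $s$. Testing $\Delta g$ against a cutoff in $t$ shows that its Riesz mass in $|t|\le\delta/2$ is at most $CM/\delta$ per period.

Now test against $\chi(t)e^{-2\pi|mt|-2\pi ims}$, where $\chi$ is a cutoff at scale $\delta$, equal to one near $0$ and supported in $|t|\le\delta/2$. The Laplacian of this test function is the measure $-4\pi|m|e^{-2\pi ims}ds$ on $\{t=0\}$, plus a function of $L^1$ norm at most $C/\delta$. Hence the Fourier coefficients of $g$ on $\{t=0\}$ satisfy
$$|\hat g(m)|\le\frac{CM}{\delta|m|},\qquad m\neq0.$$

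By Parseval's identity in each variable, the modes of $u_y$ with $|m|>R$ have total $L^2$ norm at most $CM\delta^{-1}R^{-1/2}$. By (1.3), averaging multiplies the modes with $0<|m|\le R$ by factors of size at most $CR^\tau/k$. Take $R=k^{2\sigma}$. ∎

A map $B:\mathbb T^d\to PSL(2,\mathbb R)$ has degree $k\in\mathbb Z^d$ if it is homotopic to $R_{k\cdot x/2}$. Conjugation by $B$ changes the fibered rotation number $\varrho$ by $k\cdot\omega/2$, modulo $\frac12\mathbb Z$.

We need Eliasson's local theorem [17] with polynomial dependence on the width of the strip. The form below is obtained by iterating the KAM step [11, Proposition 3.1], with errors $\varepsilon_0^{2^j}$ and losses of width $2^{-j-2}r$; see also [23]. For the last assertion, see [17] and [21].

**Theorem A.2.** *There are $c_*>0$ and $D\ge1$, depending only on $d,\gamma,\tau$, with the following property. Let $0<r\le1$, and let $A$ be a real cocycle with $\|A-R_\theta\|_r<c_*r^D$. For every $\varepsilon>0$ that is small in terms of $r$ and $\omega$, there are $B:\mathbb T^d\to PSL(2,\mathbb R)$, analytic on $\mathbb T^d_{r/2}$, and $A_*\in SL(2,\mathbb R)$ with $\|A_*\|\le2$, such that*
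$$\|B*A-A_*\|_{r/2}\le\varepsilon,\qquad\|B\|_0\le\varepsilon^{-D},\qquad|\deg B|\le|\log\varepsilon|^D .$$
*Suppose in addition that $2\varrho$ is Diophantine with respect to $\omega$, that is, $\operatorname{dist}(2\varrho-k\cdot\omega,\mathbb Z)\ge c(1+|k|)^{-s}$ for some $c,s>0$ and all $k\in\mathbb Z^d$. Then $A$ is analytically conjugate to a constant rotation.*

**Lemma A.3.** *Let $A_*\in SL(2,\mathbb R)$ satisfy $\|A_*\|\le2$ and have spectral radius $e^t$, and let $0<\varepsilon\le1$. Every complex cocycle uniformly within $\varepsilon$ of $A_*$ has Lyapunov exponent at most $t+C\sqrt\varepsilon$. If $t\ge C\sqrt\varepsilon$, every real cocycle of this kind is uniformly hyperbolic and has rotation number in $\frac12\mathbb Z$.*

*Proof.* Triangularize $A_*$ in an orthonormal basis, chosen real if $t>0$. Rescaling one basis vector by $\sqrt\varepsilon$ makes the cocycle diagonal up to $O(\sqrt\varepsilon)$. This gives the upper bound. For $t\ge C\sqrt\varepsilon$ it gives a constant strictly invariant cone, which implies the remaining assertions. ∎

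## Appendix B. Weyl Functions and Reflectionless Operators

For the general theory summarized here we refer to [14].

The function $N$ is continuous, $\mathcal E=\operatorname{supp}dN$, and $N(E)=1-2\varrho(A^E)$. A real $E$ lies outside $\mathcal E$ exactly when $A^E$ is uniformly hyperbolic. The Thouless formula reads
$$L(z)=\int\log|z-t|\,dN(t). \tag{B.1}$$

For $z\notin\mathcal E$, let $u^\pm$ be nonzero solutions of $H_xu=zu$ that are square summable at $\pm\infty$. Put
$$m_\pm(z,x)=u_0^\pm/u_{-1}^\pm. \tag{B.2}$$
Then $m_-$ and $-m_+$ are Herglotz functions, meromorphic off $\mathcal E$, with $m_-\sim z$ and $m_+\sim1/z$ at infinity. They satisfy
$$m_\pm(z,x+\omega)=z-v(x)-1/m_\pm(z,x),\qquad\int\log|m_-|\,dx=L(z). \tag{B.3}$$

The diagonal Green's function $g_n(z)=\langle\delta_n,(H_x-z)^{-1}\delta_n\rangle$ equals $u_n^+u_n^-$ divided by the Wronskian. It has at most one zero, necessarily simple, in each bounded gap, and no other zeros in $\mathbb C\setminus\mathcal E$.

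The operator $H_x$ is reflectionless on a Borel set $Z$ if
$$m_+(E+i0,x)=\overline{m_-(E+i0,x)}\quad\text{for a.e. }E\in Z .$$
Each $g_n(E+i0)$ is then purely imaginary almost everywhere on $Z$.

**Theorem B.1** (Kotani, Remling; see [14], [26]). *For a Borel set $Z$, the following are equivalent: $L=0$ almost everywhere on $Z$; some $H_x$ is reflectionless on $Z$; every $H_x$ is reflectionless on $Z$. In this case $N'>0$ almost everywhere on $Z$.*

**Theorem B.2** (Poltoratski and Remling [25]). *Suppose that a Herglotz function has purely imaginary boundary values almost everywhere on $Z$. Then the singular part of its measure is carried by the set of points $E$ at which $|Z\cap(E-\delta,E+\delta)|=o(\delta)$.*

A compact set $\mathcal E\subset\mathbb R$ is a *Parreau–Widom set* if it is regular for the Dirichlet problem and the maxima of $G(\cdot,\infty)$ over the bounded gaps have a finite sum. Homogeneous sets have this property [22].

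**Theorem B.3** (Sodin and Yuditskii [28, Theorem D]; see also [13]). *On a Parreau–Widom set $\mathcal E$, the harmonic measures $\mathrm{hm}_z$ of $\overline{\mathbb C}\setminus\mathcal E$ are absolutely continuous. Let $F$ be a Herglotz function that is meromorphic on $\overline{\mathbb C}\setminus\mathcal E$, real on the gaps, and has at most one zero and one pole in each gap, including the gap through infinity. Then*
$$\log|F(z)|=\int_{\mathcal E}\log|F(t+i0)|\,d\,\mathrm{hm}_z(t)+\sum_{F(p)=\infty}G(z,p)-\sum_{F(q)=0}G(z,q).$$
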